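\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathptmx}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\T}{\overline{\mathcal T}}
\newcommand{\C}{\mathcal C}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\R}{\mathbb R}
\newcommand{\ray}{\mathbf r}
\newcommand{\g}{\mathbf g}
\newcommand{\bd}{\partial}

\begin{document}

\title{\bf An ending lamination theorem for all Weil-Petersson rays}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brock, Masur and Minsky showed that a recurrent Weil-Petersson geodesic ray is determined asymptotically by its ending lamination. We prove an ending lamination theorem with no hypothesis on the ray. The lamination, the limiting hyperbolic structure on its complement, and at most $2k-2$ real parameters determine the strong asymptote class, where $k$ is the rank of the metric. This count is sharp. The parameters disappear unless the ray converges to the product strata, but they can be present even for a uniquely ergodic filling lamination. The main step is to show that Weil-Petersson geodesics do not backtrack in the curve complex of any non-annular subsurface. We also prove the conjecture that a ray without pinching curves has a filling ending lamination.
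\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be an orientable surface of genus $g$ with $n$ punctures and complexity $\xi(S)=3g-3+n\ge1$. A \emph{domain} is a connected essential subsurface of complexity at least one, possibly $S$ itself. The largest number of disjoint domains is
$$k=\lfloor(\xi(S)+1)/2\rfloor .$$

Brock, Masur and Minsky \cite{BMM1} attach an \emph{ending lamination} $\lambda(\ray)$ to each Weil-Petersson geodesic ray $\ray$ in $\Teich(S)$. It is the union of the \emph{pinching curves}, whose lengths tend to zero along $\ray$, and the supports of the limits in $\PML(S)$ of sequences of distinct Bers curves along $\ray$. Their main theorem says that if $\ray$ recurs to the thick part, then every ray with the same ending lamination is strongly asymptotic to $\ray$. This conclusion fails for general rays. We show that what the lamination leaves undetermined is finite-dimensional and flat.

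Rays have infinite length and unit speed. Two rays are \emph{asymptotic} if they stay a bounded distance apart. The \emph{angle} $\theta\in[0,\pi]$ between asymptote classes is defined by $2\sin(\theta/2)=\lim d(\ray(t),\ray'(t))/t$. The distance between asymptotic rays is
$$\inf_a\lim_{t\to\infty}d(\ray(t),\ray'(t+a)),$$
and they are \emph{strongly asymptotic} if it vanishes.

The \emph{irrational part} of $\lambda(\ray)$ is obtained by deleting its closed leaves. We will see in Theorem~\ref{structure} that $\ray(t)$ converges on the complement of the domains filled by the irrational part. We call the limit the \emph{limit surface} of $\ray$. It carries no information when $\lambda(\ray)$ fills $S$. Finally, let $\Pi$ be the union of the closed strata of the completion whose nodes cut out at least two domains.

\begin{theorem}{\sc (Ending Lamination Theorem)}\label{elt}
Let $\ray$ be any Weil-Petersson geodesic ray in $\Teich(S)$.
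\begin{enumerate}
\item Consider the rays whose ending laminations have the same irrational part as $\lambda(\ray)$. With the angle metric, their asymptote classes form a space isometric to a convex subset of the unit sphere in $\R^k$, containing no antipodal pair.
\item Consider the rays that are asymptotic to $\ray$ and have the same limit surface. Their strong asymptote classes form a space isometric to a subset of $\R^{k-1}$.
\item If $d(\ray(t),\Pi)$ does not tend to $0$, then every ray with ending lamination $\lambda(\ray)$ is strongly asymptotic to $\ray$.
\end{enumerate}
\end{theorem}

One may think of the parameters in (1) and (2) as the relative speeds and the relative time shifts of motions in disjoint subsurfaces. Both dimension bounds are attained on every $S$. A recurrent ray satisfies the hypothesis of (3), so (3) contains the theorem of \cite{BMM1}.

For filling laminations we determine exactly when recurrence can simply be dropped.

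\begin{theorem}{\sc (Filling Laminations)}\label{filling}
If $\xi(S)\le3$, any two rays with the same filling ending lamination are strongly asymptotic. If $\xi(S)\ge4$, some uniquely ergodic filling lamination is the ending lamination of a continuum of pairwise non-asymptotic rays.
\end{theorem}

By contrast, Teichm\"uller rays with a common uniquely ergodic vertical foliation are strongly asymptotic \cite{Ma2}.

The next result describes the ending lamination itself. Its last sentence is Conjecture~1.9 of \cite{BMM1}. Here $\EL(Y)$ is the space of minimal filling measurable laminations on $Y$.

\begin{theorem}{\sc (Structure of Ending Laminations)}\label{structure}
For each ray $\ray$ in $\Teich(S)$ there are disjoint domains $Y_1,\dots,Y_p$, with $p\ge1$, and laminations $\lambda_i\in\EL(Y_i)$, such that $\lambda(\ray)$ is the union of the $\lambda_i$ and the pinching curves. Every component of $\bd Y_i$ is a pinching curve. On each other component of $S\setminus\bigcup\bd Y_i$, the surfaces $\ray(t)$ converge in the Weil-Petersson completion. In particular, if $\ray$ has no pinching curve, then $\lambda(\ray)$ fills $S$.
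\end{theorem}

\head{Combinatorics of geodesics.} These results rest on the following description of arbitrary geodesics. We write $d_Y$ for distance after projection to the curve complex $\C(Y)$.

\begin{theorem}{\sc (No Backtracking)}\label{nb}
Let $\g$ be a geodesic in the Weil-Petersson completion, and let $Y$ be a domain.
\begin{enumerate}
\item There is $D=D(S)$ such that for $s\le t\le u$,
$$d_Y(\g(s),\g(t))+d_Y(\g(t),\g(u))\le d_Y(\g(s),\g(u))+D .$$
\item For each $\epsilon>0$ there is $N=N(S,\epsilon)$ such that if $d_Y(\g(s),\g(u))\ge N$, then $\ell_{\bd Y}(\g(t))\le\epsilon$ for some $t\in[s,u]$.
\end{enumerate}
\end{theorem}

Thus Weil-Petersson geodesics project to uniform unparametrized quasi-geodesics in the curve complex of every domain. We also obtain a combinatorial criterion for Theorem~\ref{elt}(3).

\begin{cor}\label{narrow}
Suppose $d_Y(\ray(0),\ray(t))$ is bounded uniformly over all $t$ and all domains $Y$ that are disjoint from some other domain. Then every ray with ending lamination $\lambda(\ray)$ is strongly asymptotic to $\ray$.
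\end{cor}

\head{Earlier work.} The closest extension of the theorem of \cite{BMM1} is due to Modami \cite{Mo2}. He treats rays whose end invariants are narrow and have bounded annular coefficients. Corollary~\ref{narrow} removes the annular hypothesis. In complexity at most three, Brock and Masur \cite{BrM} described the asymptote classes of rays by weighted laminations, using relative hyperbolicity. Examples of distinct rays with the same filling ending lamination, due to Brock, are announced in \cite{BMM1}. What Theorem~\ref{filling} adds to these is unique ergodicity and the exact range of surfaces.

For Teichm\"uller geodesics, the analogues of Theorem~\ref{nb} are due to Masur and Minsky \cite{MM1} and Rafi \cite{Ra1,Ra2}. Weil-Petersson geodesics were known to follow hierarchy paths under bounded non-annular combinatorics \cite{BMM2} and for narrow end invariants \cite{Mo1}. Hamenst\"adt \cite{Ha} records the general question as open even for $Y=S$. Minsky and Modami \cite{MiMo} showed that a curve can become short without bounding a subsurface of large projection, so Theorem~\ref{nb}(2) has no converse.

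We prove nothing about annular projections, and we do not determine which convex set occurs in Theorem~\ref{elt}(1) for a given lamination.

\head{Plan of the paper.} Section~\ref{prelim} collects background. Section~\ref{back} proves Theorem~\ref{nb}, and section~\ref{ends} deduces Theorem~\ref{structure}. Section~\ref{main} proves Theorem~\ref{elt} and Corollary~\ref{narrow}. Section~\ref{examples} proves Theorem~\ref{filling}.

\section{Strata, projections, and limits}\label{prelim}

\head{The completion.} Write $\T(S)$ for the Weil-Petersson completion of $\Teich(S)$. We use the following facts.
\begin{itemize}
\item[(W1)] $\T(S)$ is $\mathrm{CAT}(0)$, and $\Teich(S)$ is a convex, negatively curved Riemannian manifold in it. For a multicurve $\sigma$, the set $Q_\sigma=\{\ell_\sigma=0\}$ is closed and convex. It is the metric product of the spaces $\T(W)$, over the domains $W$ that are components of $S\setminus\sigma$. It is also the common fixed set of the Dehn twists about $\sigma$. See \cite{Ma1,DW,Wo1}.
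\item[(W2)] Length functions are convex on $\T(S)$ and strictly convex on $\Teich(S)$. We have $d(x,Q_\sigma)^2\le2\pi\ell_\sigma(x)$, and $\|\nabla\ell_\gamma\|$ is bounded by a continuous function of $\ell_\gamma$, independent of $\gamma$ \cite{Wo2}. So length functions are uniformly continuous where they are bounded.
\item[(W3)] Locally compact subsets of asymptotic cones of $\T(S)$ have dimension at most $k$ \cite{BM1}.
\end{itemize}
For a domain $W$, let $p_W\colon\T(S)\to\T(W)$ be the nearest point projection to $Q_{\bd W}$, followed by projection to the factor. It is $1$-Lipschitz. Convexity of the metric gives one more fact.
\begin{itemize}
\item[(W4)] The distance to $Q_\sigma$ is convex along geodesics. A geodesic with endpoints within $\epsilon$ of $Q_\sigma$ stays within $\epsilon$ of the constant speed geodesic joining their projections. The components of the latter in the factors of $Q_\sigma$ are constant speed geodesics.
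\end{itemize}

\head{Subsurface projections.} A curve \emph{cuts} a domain if it cannot be isotoped off it, and \emph{misses} it otherwise. Two domains \emph{overlap} if they are neither disjoint nor nested. For $x\in\T(S)$, let $\pi_Y(x)\subset\C(Y)$ be the projection of a Bers pants decomposition containing the nodes of $x$. We write $[x,y]_Y$ for a geodesic between projections and $(y|z)_x$ for the Gromov product.

Two sets are \emph{near} if their distance is $O(1)$, a bound depending only on $S$. We fix a constant $K$ much larger than all such bounds. The notation $a\lesssim b$ means $a\le Cb+C$, where $C$ may also depend on $K$, and $a\asymp b$ means that this holds both ways. Put $[a]_L=a$ if $a\ge L$, and $[a]_L=0$ otherwise.
\begin{itemize}
\item[(C1)] $\C(Y)$ is Gromov hyperbolic, and $\pi_Y$ is coarsely Lipschitz on $\T(S)$. Disjoint curves cutting $Y$ have near projections. A curve of bounded length on $x$ that cuts $Y$ projects boundedly close to $\pi_Y(x)$. If $V\subset Y$ and $\gamma\in\pi_Y(x)$ cuts $V$, then $\pi_V(\gamma)$ is near $\pi_V(x)$. See \cite{MM1,MM2,Br}.
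\item[(C2)] If $Y$ and $V$ overlap and $x$ is a point, or a multicurve cutting both, then $\min\{d_Y(x,\bd V),d_V(x,\bd Y)\}=O(1)$ \cite{Be}.
\item[(C3)] If $V\subsetneq Y$ and every vertex of a geodesic in $\C(Y)$ cuts $V$, then its projection to $\C(V)$ has diameter $O(1)$ \cite{MM2}.
\item[(C4)] For every threshold $L$ above some $O(1)$ bound, with constants depending on $L$,
$$d(x,y)\asymp\sum_Y[d_Y(x,y)]_L,\qquad d(x,Q_\sigma)\asymp\sum_{Y\text{ cut by }\sigma}[d_Y(x,\sigma)]_L .$$
The sums are over domains \cite{MM2,Br,BM1}.
\item[(C5)] Any three points have a \emph{median}: a point whose projection to each $\C(Y)$ is near a center of the projected triangle \cite{BM2,BHS}.
\item[(C6)] The domains can be given finitely many colors so that distinct domains of one color overlap \cite{BBF}. By (C2), the domains of one color with $d_Y(x,y)\ge K/2$ carry a total order, the \emph{time order} from $x$ to $y$. Here $Y<V$ when $\pi_V(\bd Y)$ is near $\pi_V(x)$, and then $\pi_Y(\bd V)$ is near $\pi_Y(y)$.
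\item[(C7)] The Gromov boundary of $\C(Y)$ is $\EL(Y)$. If a sequence in $\C(Y)\cup\EL(Y)$ converges to $\lambda\in\EL(Y)$, then every accumulation point in $\PML(Y)$ of measures on its terms is supported on $\lambda$ \cite{Kl}.
\end{itemize}

We will twice use a standard consequence of (C2) and (C3).

\begin{lem}\label{chain}
Let $V_1,V_2,\dots$ be proper subdomains of $Y$ such that $V_i$ overlaps $V_{i+1}$ and $d_{V_i}(\bd V_{i-1},\bd V_{i+1})\ge K/2$. If $V_{i+1},\dots,V_{j-1}$ can be divided into $q$ consecutive blocks, each filling $Y$, then $d_Y(\bd V_i,\bd V_j)\ge q-O(1)$.
\end{lem}

\begin{proof}
For $i<l$, the multicurve $\bd V_i$ cuts $V_l$ and projects near $\bd V_{l-1}$. Indeed, if this holds for $l$, then $\bd V_i$ is far from $\bd V_{l+1}$ in $\C(V_l)$, so it crosses $\bd V_{l+1}$, and (C2) gives the claim for $l+1$. Arguing from the other side too, we get $d_{V_l}(\bd V_i,\bd V_j)\ge K/2-O(1)$ whenever $i<l<j$. So a curve missing two of the domains misses all those in between.

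By (C3), a geodesic in $\C(Y)$ from $\bd V_i$ to $\bd V_j$ has a vertex missing $V_l$ for each $l$ between $i$ and $j$. The vertices obtained from the first members of the blocks are distinct, since no curve in $Y$ misses a whole block.
\end{proof}

\head{Sequences.} Fix a nonprincipal ultrafilter $\omega$. In limiting arguments we suppress the index $n$. A point, time, curve or domain then means a sequence of such objects, statements hold for $\omega$-almost every $n$, and limits are taken along $\omega$.

A \emph{node} of a point $x$ is a curve whose length on $x$ tends to $0$. The nodes form a multicurve $\nu(x)$. Let $X^\omega$ be an ultralimit of $\T(S)$ with moving basepoints and no rescaling. It is a complete $\mathrm{CAT}(0)$ space with the following properties.
\begin{itemize}
\item[(U1)] Points close enough to $x$ have their nodes in $\nu(x)$.
\item[(U2)] The points whose nodes include $\sigma$ form a convex product, with one factor for each complementary domain $W$ of $\sigma$. If $\nu(x)=\sigma$, the $W$-coordinate of $x$ has a neighborhood isometric to an open subset of $\Teich(W)$.
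\item[(U3)] A curve that is a node at two points of a geodesic segment is a node at all its points. Hence all but finitely many points of the segment have only the nodes common to the whole segment.
\end{itemize}
The first two follow from (W1), (W2) and Mumford compactness. The third follows from Wolpert's Geodesic Limit Theorem \cite{Wo1}, in the form \cite[Thm.~4.5]{Mo1}. That theorem says that a sequence of segments of bounded length has a subsequence along which, outside finitely many parameter values, the curves whose lengths tend to zero form one and the same multicurve.

\section{Weil-Petersson geodesics do not backtrack}\label{back}

This section proves Theorem~\ref{nb}. A geodesic may move at very different speeds in disjoint subsurfaces, so backtracking of size $R$ might take far more time than $R$. We will isolate the part of the surface that moves by only $O(R)$, and show that all backtracking of that size is confined to it. There convexity forces constant speed, which gives a contradiction.

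For three points, let $b_Y(y,x,z)$ be the Gromov product $(y|z)_x$ in $\C(Y)$, and let $B(y,x,z)$ be the distance from $x$ to a median. By (C4) and (C5), $B$ is coarsely Lipschitz and
$$B(y,x,z)\asymp\sum_Y[b_Y(y,x,z)]_L$$
for all large $L$. Theorem~\ref{nb}(1) is equivalent to a uniform bound for $B(\g(s),\g(t),\g(u))$.

\begin{lem}\label{basic}
Let $Y$ be a domain and let $\gamma\in\pi_Y(x)$.
\begin{enumerate}
\item[(i)] If $d_Y(x,y)\ge K/10$, then $\pi_V(\bd Y)$ is near $[x,y]_V$ for every $V$ cut by $\bd Y$, and $d(x,Q_{\bd Y})\lesssim d(x,y)$. If also $d_Y(x,z)\ge K/10$, then $d(x,Q_{\bd Y})\lesssim B(y,x,z)$.
\item[(ii)] For every $z$, we have $d(z,Q_\gamma)\lesssim d(z,Q_{\bd Y})+\sum_{V\subset Y}[d_V(x,z)]_{2K}$.
\item[(iii)] If $\sigma$ cuts $Y$ and $(x|z)_\sigma\ge K$ in $\C(Y)$, then $\gamma$ crosses $\sigma$, and
$$d(x,Q_\gamma)+d(z,Q_\gamma)\lesssim d(x,Q_\sigma)+d(z,Q_\sigma).$$
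\end{enumerate}
\end{lem}

\begin{proof}
(i) A domain $V$ cut by $\bd Y$ overlaps $Y$ or properly contains it. The first claim is (C2) or (C3), respectively. It gives $d_V(x,\bd Y)\le d_V(x,y)+O(1)$. If it holds for $z$ as well, then $d_V(x,\bd Y)\le b_V(y,x,z)+O(1)$. Now apply (C4).

(ii) Let $\gamma$ cut $V$. If $V\subset Y$, then $\pi_V(\gamma)$ is near $\pi_V(x)$. Otherwise $\bd Y$ cuts $V$, and $\pi_V(\gamma)$ is near $\pi_V(\bd Y)$. Again apply (C4).

(iii) The geodesic $[x,z]_Y$ is far from $\pi_Y(\sigma)$, so $\gamma$ crosses $\sigma$. Applying (i) to $x$ and its nearest point in $Q_\sigma$ gives $d(x,Q_{\bd Y})\lesssim d(x,Q_\sigma)$, and likewise for $z$. Suppose $V\subset Y$ and $d_V(x,z)\ge2K$. Then $V=Y$, or by (C3) some vertex of $[x,z]_Y$ misses $V$. In both cases $\sigma$ cuts $V$, so $d_V(x,z)\le d_V(x,\sigma)+d_V(z,\sigma)+O(1)$. Now use (ii) and (C4).
\end{proof}

\head{Bad intervals.} Suppose Theorem~\ref{nb}(1) fails. Then there is a sequence of geodesic segments $\g$ for which
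$$R=\sup_{s\le t\le u}B(\g(s),\g(t),\g(u))$$
tends to infinity. A quantity $q\ge0$ is \emph{moderate} if $\lim q/R<\infty$. It is \emph{negligible} if $\lim q/R=0$, and \emph{significant} if it is not negligible.

For an interval of times $J$, let $\beta(J)\le R$ be the same supremum taken over $J$. Call $J$ \emph{bad} if $\beta(J)$ is significant. Call a multicurve $\sigma$ \emph{slow} on $J$ if $\sup_Jd(\g,Q_\sigma)$ is moderate. By convexity, it suffices to check this at the endpoints of $J$.

\begin{lem}\label{subdiv}
Let $t_0<t_1<t_2$, and put $y=\g(t_0)$, $x=\g(t_1)$, $z=\g(t_2)$ and $b_Y=b_Y(y,x,z)$. Let $\mathcal A$ be a set of domains for which $\sum_{Y\in\mathcal A}[b_Y]_K$ is significant.
\begin{enumerate}
\item[(a)] There is $\delta>0$ such that, for every $M$, the interval $[t_0,t_2]$ contains $M$ disjoint intervals $I$ with $\beta(I)\ge\delta R$.
\item[(b)] Some curve that cuts a member of $\mathcal A$ is slow on a bad subinterval of $[t_0,t_2]$.
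\end{enumerate}
In particular, (a) applies to every bad interval.
\end{lem}

\begin{proof}
We may assume that the members of $\mathcal A$ have one color and satisfy $b_Y\ge K$.

\emph{Case 1: $\max_{\mathcal A}b_Y$ is negligible.} Give $\mathcal A$ the time order from $y$ to $x$. If $Y<V$, then $\pi_Y(\bd V)$ is near $\pi_Y(x)$. So (C2) gives, for any point $w$,
\begin{equation}\label{order}
d_Y(x,w)\ge K/5\quad\Longrightarrow\quad\pi_V(w)\text{ is near }\pi_V(\bd Y).
\end{equation}
Taking $w=y$ shows that $d_V(x,\bd Y)\ge b_V-O(1)$. Call $Y$ \emph{low} if the domains $V>Y$ carry at least half of $\sum_{\mathcal A}b_V$. The number of low domains tends to infinity. By (C4), there is $\delta_0>0$ with $d(x,Q_{\bd Y})\ge\delta_0R$ for all of them.

For each $Y\in\mathcal A$, choose intervals $I_Y\subset[t_0,t_1]$ and $I_Y'\subset[t_1,t_2]$ along which $d_Y(x,\g)$ passes between $K/4$ and $3K/4$, up to $O(1)$, while staying in $[K/5,4K/5]$. By \eqref{order}, the intervals belonging to different domains are disjoint. Choose $u\in I_Y$ and $u'\in I_Y'$ at which $d_Y(x,\g)=K/2+O(1)$. Lemma~\ref{basic}(i) gives
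$$d(\g(u),Q_{\bd Y})\lesssim\beta(I_Y),\qquad d(\g(u'),Q_{\bd Y})\lesssim\beta(I_Y').$$
If $Y$ is low, convexity shows that one of these two distances is at least $\delta_0R$. This proves (a).

The same inequalities show that $\bd Y$ is slow on $[u,u']$. By \eqref{order}, we have $b_V(\g(u),x,\g(u'))\ge b_V-O(1)$ for all $V>Y$. So $[u,u']$ is bad when $Y$ is low. A component of $\bd Y$ cuts some such $V$, which proves (b).

\emph{Case 2: $b=b_Y$ is significant for some $Y\in\mathcal A$.} Parametrize $[x,y]_Y$ by arclength $c(s)$, starting at $x$. Put $h(w)=(y|w)_x$ in $\C(Y)$, so that $\pi_Y(w)$ projects to this geodesic near $c(h(w))$. Then $h(x)=O(1)$, while $h(y)$ and $h(z)$ are at least $b-O(1)$.

Fix $M$, and take $2M$ evenly spaced levels $s\in[b/2,3b/4]$. For each level choose intervals $I_s\subset[t_0,t_1]$ and $I_s'\subset[t_1,t_2]$ along which $h\circ\g$ passes between $s-K$ and $s+K$ while staying in that range, up to $O(1)$. Intervals at different levels are disjoint. Choose $u\in I_s$ and $u'\in I_s'$ at which $h\circ\g=s+O(1)$. Let $m$ be a median of $\g(u)$ and the two endpoints of $\g|_{I_s}$, and define $m'$ similarly. Then
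$$d(\g(u),m)\le\beta(I_s),\qquad d(\g(u'),m')\le\beta(I_s').$$
By hyperbolicity, $\pi_Y(m)$ and $\pi_Y(m')$ are near $c(s)$. Lemma~\ref{basic}(i), applied to $m$ and the two endpoints, shows that $m$ is boundedly close to $Q_{\bd Y}$. The same holds for $m'$.

Let $V\subsetneq Y$. By (C3), $d_V(m,m')=O(1)$ unless $\bd V$ is near $c(s)$. Suppose it is near $c(s)$. Then (C3) shows that in $\C(V)$ the endpoints at level $s-K$ project near $x$, while the endpoints at level $s+K$ and the point $z$ project near $y$. So $\pi_V(m)$ and $\pi_V(m')$ are near $[x,y]_V$, which has length $b_V+O(1)$. Hence
$$\sum_{V\subset Y}[d_V(m,m')]_{2K}\lesssim w(s):=\sum_{V\subsetneq Y,\ \bd V\text{ near }c(s)}[b_V]_K .$$
Each $V$ contributes to at most one level, so $\sum_sw(s)\lesssim R$. Thus at least $M$ levels have $w(s)\lesssim R/M$. At such a level choose $\gamma\in\pi_Y(m)$. Lemma~\ref{basic}(ii) gives
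$$d(\g(u),Q_\gamma)\lesssim\beta(I_s),\qquad d(\g(u'),Q_\gamma)\lesssim\beta(I_s')+R/M ,$$
with constants independent of $M$. On the other hand, $b/2\lesssim d_Y(x,\gamma)\lesssim d(x,Q_\gamma)$. For large $M$, convexity now gives $\max\{\beta(I_s),\beta(I_s')\}\ge\delta R$, with $\delta$ independent of $M$. This proves (a).

Finally, $\gamma$ cuts $Y$ and is slow on $[u,u']$. This interval is bad because $b_Y(\g(u),x,\g(u'))\ge s-O(1)$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nb}(1)]
Let $\Gamma$ be a finite set of curves, each slow on a bad interval $J$. The maximal domains missed by $\Gamma$ are disjoint; call them $W_1,\dots,W_q$. Choose $J$ and $\Gamma$ to minimize $\sum\xi(W_j)$. Adding a curve that cuts some $W_j$ lowers this sum. Therefore:
\begin{equation}\label{min}
\text{a curve that is slow on a bad subinterval of $J$ misses every $W_j$.}
\end{equation}
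Put $\sigma=\bigcup\bd W_j$. It is disjoint from $\Gamma$, and every domain cut by $\sigma$ is cut by $\Gamma$. So $\sigma$ is slow on $J$, by (C4). By Lemma~\ref{subdiv}(a), $J$ contains disjoint bad intervals $J_1<J_2<J_3$.

\emph{Step 1: $\sup_{J_2}d(\g,Q_\sigma)$ is negligible.} Let $t\in J_2$. Say that $s\in J$ is \emph{linked} to $t$ if $(\g(s)|\g(t))_\sigma\ge K$ in $\C(Y)$ for some $Y$ cut by $\sigma$. In that case Lemma~\ref{basic}(iii) provides a curve that is slow between $s$ and $t$ and crosses $\sigma$. This curve cuts some $W_j$. By \eqref{min}, the interval between $s$ and $t$ is not bad.

Let $t_2$ be the first of the times $t,t+1,t+2,\dots$ that is not linked to $t$. It exists in $J$ because $J_3$ is bad. The interval $[t,t_2]$ is not bad, since either $t_2=t$ or $t_2-1$ is linked to $t$. Define $t_0\le t$ in the same way, using $J_1$. Then $[t_0,t_2]$ is not bad either. Otherwise it would contain two disjoint bad intervals by Lemma~\ref{subdiv}(a), and one of them would lie in $[t_0,t]$ or in $[t,t_2]$.

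Now let $\sigma$ cut $Y$. As $t_0$ and $t_2$ are not linked to $t$, both $[\g(t),\g(t_0)]_Y$ and $[\g(t),\g(t_2)]_Y$ pass within $K+O(1)$ of $\pi_Y(\sigma)$. Hence
$$d_Y(\g(t),\sigma)\le b_Y(\g(t_0),\g(t),\g(t_2))+3K .$$
By (C4), $d(\g(t),Q_\sigma)\lesssim\beta([t_0,t_2])$, which is negligible.

\emph{Step 2: the contradiction.} For an ordered triple of times in a subinterval $I\subset J_2$, split $\sum_Y[b_Y]_K$ into three parts. The domains lying in some $W_j$ contribute a negligible amount, by Lemma~\ref{subdiv}(b) and \eqref{min}. The domains cut by $\sigma$ contribute a negligible amount, by Step 1 and (C4). The remaining domains lie in the other components of $S\setminus\sigma$. Let $P$ be the product of the corresponding factors of $Q_\sigma$.

By Step 1 and (W4), $\g|_{J_2}$ is negligibly close to a geodesic in $Q_\sigma$, whose component in $P$ has constant speed. This component has moderate length, by (C4), because every domain belonging to $P$ is cut by a curve of $\Gamma$. So there is a constant $C$ such that, for all $I\subset J_2$,
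$$\beta(I)\le C\,\frac{|I|}{|J_2|}\,R+o(R).$$
But by Lemma~\ref{subdiv}(a), for every $M$ some $I\subset J_2$ has $|I|\le|J_2|/M$ and $\beta(I)\ge\delta R$. This is impossible for large $M$.
\end{proof}

From now on we count $D$ among the $O(1)$ constants and enlarge $K$ accordingly.

\begin{proof}[Proof of Theorem~\ref{nb}(2)]
We again argue with sequences. Call an interval \emph{long} if the distance in $\C(Y)$ between the endpoints of $\g$ on it tends to infinity. Fix a component $\gamma$ of $\bd Y$. It suffices to show that $\inf_Jd(\g,Q_\gamma)\to0$ for every long $J$. Indeed, split $J$ into three long intervals and apply this to the outer two. By convexity, $\gamma$ is then a node throughout the middle one, and we can repeat there with the other components of $\bd Y$.

Suppose the infimum has a positive limit. By part (1) and Lemma~\ref{basic}(i), $d(\g,Q_\gamma)$ is bounded on a long subinterval. A bounded convex function has bounded variation, so it tends uniformly to a constant on some long subinterval. We may thus assume that $d(\g,Q_\gamma)\to a>0$ uniformly on $J$.

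Move the endpoints of $\g|_J$ along shortest paths toward $Q_\gamma$, until they are at a small distance $a'\in(0,a)$ from it. The geodesic joining the new endpoints stays within $a'$ of $Q_\gamma$ and within $a-a'+o(1)$ of $\g$. So its distance from $Q_\gamma$ tends uniformly to $a'$. Replace $\g$ by this geodesic. By (W2), $\ell_\gamma$ is now bounded away from $0$ and $\infty$. Shrinking $J$ again, we may assume that $\ell_\gamma\circ\g$ tends uniformly to a positive constant.

Among the times $t$ for which the part of $J$ after $t$ is long, choose one that maximizes the complexity of the component $W$ of $S\setminus\nu(\g(t))$ containing $\gamma$. Let $\Lambda$ be a finite set of curves that fills $W$ and has bounded length on $\g(t)$. Some member of $\Lambda$ crosses $\gamma$, and so cuts $Y$. By (C1), $\ell_\Lambda$ cannot stay bounded on a long interval. So there is a first time $s>t$ at which $\ell_\Lambda$ has doubled, and the part of $J$ after $s$ is still long.

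No node of $\g(s)$ crosses $\Lambda$. By maximality, $W$ is therefore also a component of $S\setminus\nu(\g(s))$. By (W4), after applying mapping classes, $p_W\circ\g|_{[t,s]}$ converges to a geodesic segment in a compact sublevel set of $\ell_\Lambda$ in $\Teich(W)$. This segment is nonconstant, since $\ell_\Lambda$ doubles along it. Yet $\ell_\gamma$ is constant along it, contradicting strict convexity.
\end{proof}

\section{Ending laminations of arbitrary rays}\label{ends}

Call a domain $Y$ \emph{active} for a ray $\ray$ in $\T(S)$ if $\pi_Y\circ\ray$ is unbounded. By Theorem~\ref{nb}(1) and (C7), $\pi_Y(\ray(t))$ then converges to a lamination $\lambda_Y\in\EL(Y)$. Asymptotic rays have the same active domains and the same laminations $\lambda_Y$. The existence statement in the next lemma parallels a fact about hierarchy rays in \cite{DHS}.

\begin{lem}\label{active}
Every ray in $\T(S)$ has an active domain. If $Y$ is active, then $\ell_{\bd Y}(\ray(t))\to0$. Distinct active domains are disjoint.
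\end{lem}

\begin{proof}
If $Y$ is active, Theorem~\ref{nb}(2) makes $\ell_{\bd Y}$ arbitrarily small at arbitrarily late times. By convexity it tends to $0$. So no domain cut by $\bd Y$ is active, which gives disjointness.

Suppose no domain is active. By (C4), infinitely many domains $V$ of one color satisfy $d_V(\ray(0),\ray(t))\ge2K$ for some $t$. By Theorem~\ref{nb}(1), each satisfies $d_V(\ray(0),\ray(t))\ge K$ for all later $t$. Their time order depends only on $\ray(0)$. Choose a strictly monotone sequence $V_1,V_2,\dots$ in this order. After discarding finitely many terms, all its tails fill the same domain $Y$. Lemma~\ref{chain} gives $d_Y(\bd V_1,\bd V_j)\to\infty$. By Lemma~\ref{basic}(i), each $\pi_Y(\bd V_j)$ is near $[\ray(0),\ray(t)]_Y$ for large $t$. So $Y$ is active, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
Let $Y_1,\dots,Y_p$ be the active domains, and put $\lambda_i=\lambda_{Y_i}$ and $\sigma=\bigcup\bd Y_i$. By Lemma~\ref{active}, $\sigma$ consists of pinching curves.

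Let $W$ be a domain that is a component of $S\setminus\sigma$ other than the $Y_i$. Given $\epsilon>0$, a tail of $\ray$ stays within $\epsilon$ of a ray in $Q_\sigma$. The $W$-component of that ray is constant, since otherwise Lemma~\ref{active}, applied to $W$, would give another active domain. So $p_W(\ray(t))$ is Cauchy, and it converges in $\T(W)$. These limits make up the limit surface.

Only finitely many Bers curves occur in bounded time, and at late times the Bers curves are disjoint from $\sigma$. Those lying in a component $W$ as above have bounded length on the limit surface by (W2), so there are finitely many. Those lying in $Y_i$ converge to $\lambda_i$ in $\C(Y_i)\cup\EL(Y_i)$. By (C7), the supports of the limits of sequences of distinct Bers curves are exactly the $\lambda_i$.

If there is no pinching curve, then $\sigma$ is empty, so $Y_1=S$.
\end{proof}

\section{The ending lamination theorem}\label{main}

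We prove the three parts of Theorem~\ref{elt} in turn.

\head{Asymptote classes.} Fix $o\in\Teich(S)$ and $\lambda\in\EL(S)$. Let $F(\lambda)$ be the set of asymptote classes of rays whose projections to $\C(S)$ converge to $\lambda$. Write $\ray_\eta$ for the ray from $o$ in the class $\eta$. For $Y\ne S$, (C3) shows that all points $x$ with $\pi_S(x)$ close enough to $\lambda$ project near one point of $\C(Y)$, which we denote by $\pi_Y(\lambda)$.

\begin{lem}\label{limit}
If $\pi_S(x_n)\to\lambda$ and the segments $[o,x_n]$ converge to a ray, then its class lies in $F(\lambda)$.
\end{lem}

\begin{proof}
By Theorem~\ref{nb}(1), the ray projects near $[o,\lambda]_Y$ for every $Y$. So no proper domain is active. By Lemma~\ref{active}, $S$ is active, and its lamination must be $\lambda$.
\end{proof}

\begin{prop}\label{cone}
The Euclidean cone $C(\lambda)$ over $F(\lambda)$ is isometric to a convex cone in an inner product space, and it contains no line through its apex.
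\end{prop}

\begin{proof}
Lemma~\ref{limit} shows that $F(\lambda)$ is closed. It also shows that $F(\lambda)$ contains the midpoint of any two of its points $\eta,\zeta$ at angle less than $\pi$. Indeed, that midpoint is the limit of the midpoints of $[\ray_\eta(t),\ray_\zeta(t)]$ \cite[II.9.14]{BH}, and their projections converge to $\lambda$ by Theorem~\ref{nb}(1). So $C=C(\lambda)$ is a $\mathrm{CAT}(0)$ space in which two rays from the apex bound a flat sector or form a line. The map $a\eta\mapsto(\ray_\eta(an))_n$ embeds $C$ isometrically in an asymptotic cone of $\T(S)$ \cite[II.9.8]{BH}.

We construct coordinates on $C$, modeled on the quasi-trees of \cite{BBF}. Put $h_Y(x)=(x|\lambda)_o$ in $\C(Y)$ and $L_Y=d_Y(o,\lambda)$, with $L_S=\infty$. Let the \emph{hull} be the set of points that project near $[o,\lambda]_Y$ for every $Y$. By Theorem~\ref{nb}(1), for a suitable $O(1)$ constant the hull contains
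\begin{itemize}
\item the rays $\ray_\eta$ with $\eta\in F(\lambda)$;
\item the segments joining points of these rays, along which each $h_Y$ is monotone up to $O(1)$;
\item the rays from points of these rays to classes in $F(\lambda)$, along which each $h_Y$ is nondecreasing up to $O(1)$.
\end{itemize}
On the hull, $d_Y(x,y)=|h_Y(x)-h_Y(y)|+O(1)$.

For $L_Y\ge3K$, put $\tilde h_Y=\min\{\max\{h_Y-K,0\},\,L_Y-2K\}$. For each color $c$, let $H_c$ be the sum of the $\tilde h_Y$ of that color. Suppose $Y<V$ in the time order from $o$ to $\lambda$, and $\tilde h_V(x)>0$. Then (C2) gives $\tilde h_Y(x)=L_Y-2K$. So, for two points $x$ and $y$, the differences $\tilde h_Y(x)-\tilde h_Y(y)$ within one color all have the same sign. All but at most two of the nonzero ones have absolute value $L_Y-2K\ge K$.

This has two consequences. First, (C4) gives
$$d(x,y)\asymp\sum_c|H_c(x)-H_c(y)|$$
on the hull. Second, a change of $2K$ in $H_c$ forces a change of at least $K$ in a single $\tilde h_Y$. So $H_c$ inherits the monotonicity properties of the $h_Y$, up to a bounded error.

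Passing to the asymptotic cone, we obtain Lipschitz functions $\hat H_c\colon C\to[0,\infty)$ that vanish at the apex and together separate points. They are monotone on every segment, and nondecreasing along every ray parallel to a ray from the apex. On a line through the apex they would all be constant, so there is no such line.

Fix $c$ and $s>0$, and let $E=\{\hat H_c\le s\}$. This set is closed and contains a neighborhood of the apex. Both it and its complement are convex. Hence $E$ meets each flat sector in a set $\{f\le1\}$ with $f$ linear. We may take $f\ge0$ on the sector, since otherwise a ray parallel to an edge would pass from the complement of $E$ into $E$. So the function
$$x\mapsto\inf\{a>0: x/a\in E\}$$
is linear on each sector, and therefore affine on each segment of $C$. As $c$ and $s$ vary, these affine functions separate points.

By a theorem of Hitzelberger and Lytchak \cite[Thm.~1.1]{HL}, a geodesic space whose affine functions separate points is isometric to a convex subset of a strictly convex normed space. Since $C$ is $\mathrm{CAT}(0)$, the norm on its span comes from an inner product \cite[II.1.14]{BH}.
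\end{proof}

\begin{proof}[Proof of Theorem~\ref{elt}(1)]
Let $Y_i$ and $\lambda_i$ be as in Theorem~\ref{structure}, and put $\sigma=\bigcup\bd Y_i$. A ray whose ending lamination has irrational part $\bigcup\lambda_i$ is asymptotic to a ray in the product $Q_\sigma$. By Lemma~\ref{active}, the nonconstant components of the latter are exactly those in the factors $\T(Y_i)$, and their classes lie in the sets $F(\lambda_i)$. Conversely, every such product ray is asymptotic to a ray in $\Teich(S)$, whose ending lamination then has irrational part $\bigcup\lambda_i$.

So the classes in question are the unit vectors of $\prod C(\lambda_i)$ with all components nonzero. By Proposition~\ref{cone}, they form a convex subset of a round sphere, with no antipodal pair. The cone $\prod C(\lambda_i)$ embeds isometrically in an asymptotic cone of $\T(S)$, so its dimension is at most $k$ by (W3).
\end{proof}

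\head{Strong asymptote classes.} Consider all rays $[a,\infty)\to\Teich(S)$ asymptotic to $\ray$, with the pseudometric $d_\infty(\ray_1,\ray_2)=\lim d(\ray_1(t),\ray_2(t))$. Let $Z$ be the associated complete metric space, as in \cite{Le}. It has approximate midpoints, given by the rays that leave the midpoint of $[\ray_1(T),\ray_2(T)]$ at a late time $T$. So for any sequence of times $t\to\infty$, evaluation at $t$ embeds $Z$ isometrically as a convex subset of the ultralimit $X^\omega$ based at $\ray(t)$.

Let $\tau(t)$ be the set of nodes common to all points of this subset. It contains the boundaries of the active domains. Call a point of $Z$ \emph{generic} at $t$ if it has no other nodes. By (U1) and (U3), a point with the fewest nodes is generic, and the generic points are open and dense.

A \emph{factor} at $t$ is a domain that is a component of $S\setminus\tau(t)$ and lies in an active domain. For a factor $W$, let $Z_W$ be the set of $W$-coordinates of points of $Z$. It is convex. The coordinates outside the active domains are those of the limit surface.

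\begin{prop}\label{linear}
For every $t$ and every factor $W$ at $t$, the set $Z_W$ is isometric to an interval.
\end{prop}

\begin{proof}
Suppose not, and choose a counterexample $(t,W)$ with $\xi(W)$ maximal. Then there are rays $\ray_1,\ray_2,\ray_3$, generic at $t$, whose $W$-coordinates $x_1,x_2,x_3$ are not collinear. Choose $\epsilon>0$ so that each $x_i$ is more than $3\epsilon$ from the segment joining the other two.

Let $\Lambda$ fill $W$ and have bounded length on $\ray_1(t)$. By (W2), we may take $\epsilon$ so small that $\Lambda$ has bounded length at every point $x$ with $d(x,Q_{\bd W})\le\epsilon$ and $d(p_W(x),x_1)\le\epsilon$. Let $s>t$ be the first time at which, for some $i$,
$$d(\ray_i(s),Q_{\bd W})=\epsilon\qquad\text{or}\qquad d\bigl(p_W(\ray_i(s)),p_W(\ray_i(t))\bigr)=\epsilon .$$
Such a time exists, since otherwise $\ray_1$ would have bounded projection to the active domain containing $W$. No curve of $\tau(s)$ crosses $\Lambda$, so $W$ lies in a factor $W'$ at $s$.

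\emph{We claim that $W'=W$.} If not, $Z_{W'}$ is an interval, by maximality. Say the $W'$-coordinate of $\ray_2(s)$ lies between those of $\ray_1(s)$ and $\ray_3(s)$. Then some point $y\in[\ray_1(s),\ray_3(s)]$ has the same $W'$-coordinate as $\ray_2(s)$.

The Dehn twists about $\tau(s)$ preserve $Q_{\bd W}$ and fix $Q_{\tau(s)}$ pointwise. So the nearest point projection to $Q_{\bd W}$ maps $Q_{\tau(s)}$ into itself, and there it is computed factor by factor. Thus $p_W(y)=p_W(\ray_2(s))$. By (W4), this point is within $\epsilon$ of the segment joining $p_W(\ray_1(s))$ to $p_W(\ray_3(s))$. Hence $x_2$ is within $3\epsilon$ of $[x_1,x_3]$, a contradiction. This proves the claim.

So $\bd W$ consists of nodes of every ray in the class, both at $t$ and at $s$. In particular some $\ray_i$ has moved by $\epsilon$ in $\T(W)$. Reparametrize $[t,s]$ linearly by $[0,1]$. By (W4), each ray $\rho$ in the class is $o(1)$-close on this interval to a geodesic in $Q_{\bd W}$. Let $c_\rho$ be the limit of its $W$-component, a constant speed geodesic.

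For two rays $\rho$ and $\rho'$, the distance between their $W$-components is convex on $[0,1]$, and so is the distance between their complementary components. The squares of these two functions add up to the constant $d_\infty(\rho,\rho')^2$. So both functions are constant. A nonconstant geodesic cannot keep a constant distance from a point. Since one $c_\rho$ is nonconstant, all of them are.

Write $c_i=c_{\ray_i}$, and let $v_i>0$ be its speed. By (U2), a neighborhood of $x_i$ is a negatively curved manifold. There, two nonconstant geodesics at constant distance lie on a common geodesic. So, close to $x_i$, the set $Z_W$ lies on the geodesic extending $c_i$.

The two segments from $x_i$ to the other two points therefore leave in the directions $\pm\dot c_i(0)$. They do not leave in opposite directions, as the three points are not collinear. Let $e_i=\pm1$ be their common sign. Since $d(c_i,c_j)$ is constant, we get $e_iv_i+e_jv_j=0$ for all three pairs $i\ne j$. This forces $v_1=v_2=v_3=0$, a contradiction.
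\end{proof}

\begin{proof}[Proof of Theorem~\ref{elt}(2)]
Fix $t\to\infty$, and let $q\le k$ be the number of factors at $t$. By Proposition~\ref{linear}, the rays with a given limit surface embed isometrically in $\R^q$. The time shifts of each ray form a line in $\R^q$. Any two of these lines stay a bounded distance apart, so they are parallel. The space of strong asymptote classes is the space of these lines, which embeds isometrically in $\R^{q-1}$.
\end{proof}

\head{Rays that avoid the product strata.} The next argument is a limiting form of the Gauss-Bonnet argument in \cite{BMM1}.

\begin{proof}[Proof of Theorem~\ref{elt}(3)]
Choose $t\to\infty$ with $d(\ray(t),\Pi)$ bounded below. Then every subset of $\nu(\ray(t))$ has at most one complementary domain. In particular, there is just one factor at $t$, and there is no domain outside the active one. By the preceding proof, every ray asymptotic to $\ray$ is strongly asymptotic to it.

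Suppose $\ray'$ has ending lamination $\lambda(\ray)$ but is not asymptotic to $\ray$. By part (1), the angle $\theta$ between their classes lies in $(0,\pi)$. Let $\rho_u$ be the ray from $\ray(u)$ asymptotic to $\ray'$. The angle between $\rho_u$ and $\ray$ increases to $\theta$ as $u\to\infty$ \cite[II.9.8]{BH}.

Angles are upper semicontinuous under limits. So in $X^\omega$ the asymptotic rays $\rho_t$ and $\rho_{t+1}$ make interior angles at least $\theta$ and $\pi-\theta$ with the segment $[\ray(t),\ray(t+1)]$. They therefore bound a nondegenerate flat half-strip \cite[II.9.3]{BH}.

In a small neighborhood of $\ray(t)$ in this half-strip, choose a point with the fewest nodes. By (U1), the points of the half-strip close to it all have the same nodes, and these lie in $\nu(\ray(t))$. By (U2), a flat disk then embeds isometrically in a single $\Teich(W)$. This contradicts negative curvature.
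\end{proof}

\begin{proof}[Proof of Corollary~\ref{narrow}]
By Theorem~\ref{elt}(3), it suffices to rule out $d(\ray(t),\Pi)\to0$. Suppose this holds. For $t\to\infty$, the ray converges to a line in the ultralimit based at $\ray(t)$. By (U3), some point of this line has only nodes that are common to the whole line. These nodes include a multicurve $\sigma$ with at least two complementary domains. The line has infinite length in the factor of one such domain $W$. But every subdomain of $W$ is disjoint from another domain. So (C4), applied in $W$ with a large threshold, bounds that length, a contradiction.
\end{proof}

\head{Sharpness of the dimensions.} Take $k$ disjoint domains and a pseudo-Anosov axis in the Teichm\"uller space of each. The product of the axes is a flat $\R^k$ in $\T(S)$. Its rays in the open positive orthant of directions have the same active domains and laminations, so they realize the dimension in Theorem~\ref{elt}(1). The parallel rays in one such direction form a copy of $\R^{k-1}$. Each is approximated in $d_\infty$ by rays in $\Teich(S)$ starting close to it, so the dimension in Theorem~\ref{elt}(2) cannot be lowered.

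\section{Filling laminations}\label{examples}

We now prove Theorem~\ref{filling}.

\head{Low complexity.} If $\xi(S)\le2$, then $\Pi$ is empty. If $\xi(S)=3$, then $\Pi$ is the union of the sets $Q_\gamma$ for which $\gamma$ separates two domains, and any two such curves cross. By the collar lemma, a ray converging to $\Pi$ has one of them as a pinching curve. In both cases Theorem~\ref{elt}(3) applies to every ray with filling ending lamination.

\head{The lamination.} Let $\xi(S)\ge4$. Write $S=A\cup P\cup B$, where $A$ is a domain of complexity one cut off by a single curve, $B$ is a domain, and $P$ is a pair of pants separating them. The domains $A^+=A\cup P$ and $B^+=B\cup P$ overlap and fill $S$.

Choose a pseudo-Anosov map $f_A$ supported on $A$, and a point $x_A$ on its axis in $\Teich(A)$, which exists by \cite{DW}. Choose $\phi_A$ supported on $A^+$ with $d_{A^+}(\bd A,\phi_A\bd A)\ge K$. Choose $f_B$, $x_B$ and $\phi_B$ in the same way. Let $\tau$ be the Dehn twist about $\bd A$. Given integers $n_i>0$ and $m_i$, put $\psi_0=1$ and
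$$\begin{array}{lll}
Y_i=\psi_iA,&\psi_{i+1}=\psi_i\,\tau^{m_i}f_A^{n_i}\phi_A&\text{for even }i,\\[2pt]
Y_i=\psi_iB,&\psi_{i+1}=\psi_i\,f_B^{n_i}\phi_B&\text{for odd }i.
\end{array}$$
Consecutive domains $Y_i$ are disjoint. The complements $W_i=S\setminus Y_i$ satisfy the hypotheses of Lemma~\ref{chain}, and any two consecutive ones fill $S$. So the $\bd Y_i$ form a uniform quasi-geodesic in $\C(S)$. It converges to some $\lambda\in\EL(S)$, which depends continuously on the sequence $(m_i)$.

For even $i$, let $\alpha_i\subset\Teich(Y_i)$ be the axis segment from $\psi_ix_A$ to $\psi_if_A^{n_i}x_A$. For odd $i$ define it in the same way, using $B$. Let $T_i$ be the total length of $\alpha_i,\alpha_{i-2},\alpha_{i-4},\dots$. Choose the $n_i$ so that $T_{i+1}\ge2^{i+4}T_i$. This choice does not depend on the $m_i$.

For $\epsilon>0$, consider the sequences $(m_i)$ for which the set of projective measures on $\lambda$ has diameter less than $\epsilon$ in $\PML(S)$. By (C7), they form an open set in the product topology. This set is also dense. Indeed, adding $m$ to $m_i$ moves $\lambda$ by the $m$th power of the twist about $\bd Y_i$, and as $m\to\infty$ this pushes all measures on $\lambda$ uniformly toward $\bd Y_i$. By the Baire category theorem, we may choose $(m_i)$ so that $\lambda$ is uniquely ergodic.

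\head{The rays.} Both $\alpha_i$ and $\alpha_{i+2}$ lie in $\T(W_{i+1})$. We claim that their concatenation, which has a bounded jump at the junction, distorts distances by at most an additive constant $e$ independent of $i$.

Say $i$ is even. After applying a mapping class, the two segments lie on the axis of $f_A$ and on its image under $\phi_A$, with the junction at $x_A$ and $\phi_Ax_A$. The projections of the axis to domains other than $A$ are uniformly bounded \cite[\S2]{MiMo}. Consider a geodesic from one segment to the other. By Theorem~\ref{nb}(1), its projections to all domains other than $A$ and $\phi_AA$ stay boundedly close to those of $x_A$. These two domains overlap, so by (C2) there is a point of the geodesic at which the same holds for both of them. By (C4), that point is boundedly close to $x_A$. This proves the claim.

Fix $\theta\in[\pi/6,\pi/3]$. Travel along $\alpha_0,\alpha_2,\dots$ at speed $\cos\theta$, and simultaneously along $\alpha_1,\alpha_3,\dots$ at speed $\sin\theta$. For $t\in[2T_{i-1},T_{i+1}]$, the two positions define a point
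$$c_\theta(t)\in\T(Y_{i+1})\times\T(W_{i+1})=Q_{\bd Y_{i+1}} .$$
On this interval $c_\theta$ distorts distances by at most $e$. On the subinterval $[2T_{i-1},T_i]$ it is a unit speed geodesic in the flat rectangle $\alpha_i\times\alpha_{i+1}$.

Put $v_i=c_\theta(T_i/2)$. By comparison with Euclidean triangles, the segments from $v_i$ to $v_{i+1}$ and to $v_{i-1}$ make angles $O(T_i^{-1/2})$ with the forward and backward directions of $c_\theta$. Moreover $d(o,v_i)=T_i/2+O(T_{i-1})$, and the angle at $v_i$ between $o$ and $v_{i-1}$ is $O(T_{i-1}/T_i)$. So the angle at $v_i$ between $o$ and $v_{i+1}$ is at least $\pi-\epsilon_i$, where $\sum\epsilon_i<\infty$.

The comparison angle at $o$ between $v_i$ and $v_{i+1}$ is then at most $\epsilon_i$. Hence the segments $[o,v_i]$ converge to a ray $\ray_\theta$ with
$$d\bigl(\ray_\theta(T_i/2),v_i\bigr)=o(T_i).$$
Since $v_i\in Q_{\bd Y_i}$, Lemma~\ref{limit} and Theorem~\ref{structure} give $\lambda(\ray_\theta)=\lambda$.

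Finally, $c_\theta(T_i/2)$ and $c_{\theta'}(T_i/2)$ lie in the same flat rectangle, at distance $T_i\sin(|\theta-\theta'|/2)$. So the classes of $\ray_\theta$ and $\ray_{\theta'}$ make the angle $|\theta-\theta'|$, and the rays $\ray_\theta$ are pairwise non-asymptotic. This completes the proof of Theorem~\ref{filling}. \qed

\begin{thebibliography}{BMM2}\small
\bibitem[Be]{Be} J. Behrstock, Asymptotic geometry of the mapping class group and Teichm\"uller space, \emph{Geom. Topol.} 10 (2006).
\bibitem[BHS]{BHS} J. Behrstock, M. Hagen and A. Sisto, Hierarchically hyperbolic spaces II, \emph{Pacific J. Math.} 299 (2019).
\bibitem[BM1]{BM1} J. Behrstock and Y. Minsky, Dimension and rank for mapping class groups, \emph{Ann. of Math.} 167 (2008).
\bibitem[BM2]{BM2} J. Behrstock and Y. Minsky, Centroids and the rapid decay property in mapping class groups, \emph{J. London Math. Soc.} 84 (2011).
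\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, \emph{Publ. Math. IH\'ES} 122 (2015).
\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem[Br]{Br} J. Brock, The Weil-Petersson metric and volumes of 3-dimensional hyperbolic convex cores, \emph{J. Amer. Math. Soc.} 16 (2003).
\bibitem[BrM]{BrM} J. Brock and H. Masur, Coarse and synthetic Weil-Petersson geometry: quasi-flats, geodesics and relative hyperbolicity, \emph{Geom. Topol.} 12 (2008).
\bibitem[BMM1]{BMM1} J. Brock, H. Masur and Y. Minsky, Asymptotics of Weil-Petersson geodesics I: ending laminations, recurrence, and flows, \emph{Geom. Funct. Anal.} 19 (2010); arXiv:0802.1370.
\bibitem[BMM2]{BMM2} J. Brock, H. Masur and Y. Minsky, Asymptotics of Weil-Petersson geodesics II: bounded geometry and unbounded entropy, \emph{Geom. Funct. Anal.} 21 (2011).
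\bibitem[DW]{DW} G. Daskalopoulos and R. Wentworth, Classification of Weil-Petersson isometries, \emph{Amer. J. Math.} 125 (2003).
\bibitem[DHS]{DHS} M. Durham, M. Hagen and A. Sisto, Boundaries and automorphisms of hierarchically hyperbolic spaces, \emph{Geom. Topol.} 21 (2017).
\bibitem[Ha]{Ha} U. Hamenst\"adt, Teichm\"uller flow and Weil-Petersson flow, arXiv:1505.01113.
\bibitem[HL]{HL} P. Hitzelberger and A. Lytchak, Spaces with many affine functions, \emph{Proc. Amer. Math. Soc.} 135 (2007).
\bibitem[Kl]{Kl} E. Klarreich, The boundary at infinity of the curve complex and the relative Teichm\"uller space, preprint, 1999.
\bibitem[Le]{Le} B. Leeb, A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry, \emph{Bonner Math. Schriften} 326 (2000).
\bibitem[Ma1]{Ma1} H. Masur, Extension of the Weil-Petersson metric to the boundary of Teichm\"uller space, \emph{Duke Math. J.} 43 (1976).
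\bibitem[Ma2]{Ma2} H. Masur, Uniquely ergodic quadratic differentials, \emph{Comment. Math. Helv.} 55 (1980).
\bibitem[MM1]{MM1} H. Masur and Y. Minsky, Geometry of the complex of curves I, \emph{Invent. Math.} 138 (1999).
\bibitem[MM2]{MM2} H. Masur and Y. Minsky, Geometry of the complex of curves II, \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem[MiMo]{MiMo} Y. Minsky and B. Modami, Bottlenecks for Weil-Petersson geodesics, arXiv:2001.11476.
\bibitem[Mo1]{Mo1} B. Modami, Prescribing the behavior of Weil-Petersson geodesics in the moduli space of Riemann surfaces, \emph{J. Topol. Anal.} 7 (2015).
\bibitem[Mo2]{Mo2} B. Modami, Asymptotics of a class of Weil-Petersson geodesics and divergence of Weil-Petersson geodesics, \emph{Algebr. Geom. Topol.} 16 (2016).
\bibitem[Ra1]{Ra1} K. Rafi, A characterization of short curves of a Teichm\"uller geodesic, \emph{Geom. Topol.} 9 (2005).
\bibitem[Ra2]{Ra2} K. Rafi, Hyperbolicity in Teichm\"uller space, \emph{Geom. Topol.} 18 (2014).
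\bibitem[Wo1]{Wo1} S. Wolpert, Geometry of the Weil-Petersson completion of Teichm\"uller space, \emph{Surveys in Differential Geometry} VIII (2003).
\bibitem[Wo2]{Wo2} S. Wolpert, Behavior of geodesic-length functions on Teichm\"uller space, \emph{J. Differential Geom.} 79 (2008).
\end{thebibliography}

\end{document}
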